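\documentclass[10pt]{article}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage[skip=0.45\baselineskip plus 2pt,indent=0pt]{parskip}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\setlist{itemsep=2pt,topsep=4pt}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
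\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{\Large\bfseries Asymptotically Sharp Bounds for Lattice Coverings by Convex Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Theta_L^{\mathrm{conv}}(n)$ be the supremum of the lattice covering density over convex bodies in $\R^n$, and let $\Theta_L^{\mathrm{sym}}(n)$ be the supremum over origin-symmetric ones.
Li and Liu placed these quantities between $cn\log n$ and $n\log n\,(\log\log n)^{10/3+o(1)}$, and a preprint of OpenAI lowered the upper bound to $Cn\log n$.
We determine the leading constant:
\[
  \Theta_L^{\mathrm{sym}}(n)=(1+o(1))\,n\log n
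  \qquad\text{and}\qquad
  \Theta_L^{\mathrm{conv}}(n)=(1+o(1))\,n\log n .
\]
In particular, a single lattice asymptotically attains Rogers' bound for coverings by arbitrary translates.

For the upper bound, we apply a small Gaussian linear perturbation to a random layered lattice and show that it moves the relevant lattice points into the body almost independently.
For the lower bound, we cut a ball by random slabs at three scales, so that every lattice faces $n^{(1-o(1))n}$ essentially different targets.
\end{abstract}

\section{Introduction}

\subsection{Lattice coverings and the extremal problem}

Let $K\subseteq\R^n$ be a convex body, that is, a compact convex set with interior points.
Its \emph{lattice covering density} is
\[
  \theta_L(K)\coloneqq\inf\left\{\frac{\vol(K)}{\det\Lambda}\colon \Lambda\text{ is a full-rank lattice and }\Lambda+K=\R^n\right\},
\]
an affine invariant of $K$.
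Following Li and Liu~\cite{LL}, we write $\Theta_L^{\mathrm{conv}}(n)$ for the supremum of $\theta_L(K)$ over all convex bodies in $\R^n$, and $\Theta_L^{\mathrm{sym}}(n)$ for the supremum over origin-symmetric bodies.
The problem is to find the growth of these two quantities.

Logarithms are natural, and $c,C$ denote positive absolute constants that may change from line to line.
In each proof we first fix a sufficiently small $\eps>0$ and then let $n\to\infty$.
Asymptotic notation and the threshold for $n$ may depend on $\eps$, but never on the body or the lattice.

\subsection{Previous bounds}

The benchmark is the theorem of Rogers~\cite{Rogers1957} that translates of any convex body cover $\R^n$ with density at most $n\log n+n\log\log n+5n$.
Fejes T\'oth~\cite{FT} reached the same leading term with a union of $O(\log n)$ translates of a lattice.
For one lattice, the bound $n^{\log_2\log n+O(1)}$ of Rogers~\cite{Rogers1959} stood until Ordentlich, Regev, and Weiss~\cite{ORW} proved $\Theta_L^{\mathrm{conv}}(n)\le Cn^2$.
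A lower bound of order $n$ is due to Coxeter, Few, and Rogers~\cite{CFR}.

Li and Liu~\cite{LL} identified the scale by proving
\[
  cn\log n\le\Theta_L^{\mathrm{sym}}(n)\le\Theta_L^{\mathrm{conv}}(n)\le Cn\log n\,(\log\log n)^{10/3+o(1)},
\]
and they report that $10/3$ can be replaced by $\frac23\log_2(2\pi e)$.
Two preprints of OpenAI develop their methods.
The first~\cite{OAI1} proves $\Theta_L^{\mathrm{conv}}(n)\le Cn\log n$, and the second~\cite{OAI2} extends the lower bound $cn\log n$ to coverings by arbitrary translates.
Thus the order of magnitude is known, with unspecified constants on both sides.

\subsection{Main results}

We close the remaining constant-factor gap for lattice coverings.

\begin{theorem}\label{thm:main}
As $n\to\infty$, both $\Theta_L^{\mathrm{sym}}(n)$ and $\Theta_L^{\mathrm{conv}}(n)$ equal $(1+o(1))\,n\log n$.
\end{theorem}

The two inequalities are proved separately.
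The upper bound says that the leading term of Rogers' translative estimate is available from one lattice.

\begin{theorem}\label{thm:upper}
For every $\eta>0$ and all $n\ge n_0(\eta)$, every convex body $K\subseteq\R^n$ satisfies $\theta_L(K)\le(1+\eta)\,n\log n$.
\end{theorem}

The lower bound says that the constant $1$ is best possible, even for symmetric bodies.

\begin{theorem}\label{thm:lower}
For every $\eta>0$ and all $n\ge n_0(\eta)$, some origin-symmetric convex body $K\subseteq\R^n$ satisfies $\theta_L(K)\ge(1-\eta)\,n\log n$.
\end{theorem}

\begin{remark}
The proof of Theorem~\ref{thm:lower} uses that lattices depend on only $n^2$ parameters.
It does not determine the worst-case constant for coverings by arbitrary translates.
\end{remark}

\subsection{Ideas behind the upper bound}

Normalize so that $\det\Lambda=1$ and $\vol(K)=V$.
By a completion argument of Rogers~\cite{Rogers1959}, it is enough to make the proportion of cosets of $\Lambda$ that miss $K$ slightly smaller than $n^{-n}$.
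We therefore need the Poisson value $e^{-V}$, with the correct constant in the exponent, at $V\approx n\log n$.
The constructions in \cite{LL,OAI1} stack horizontal layers and square the uncovered proportion by using two adjacent layers in each vertical direction.
The layers that they leave unused cost a constant factor.

We use layers only to produce an evenly distributed \emph{cloud} of $n^{1+o(1)}$ points near $K$ in almost every coset.
The sharp exponent comes from a further perturbation $x\mapsto x+\sigma GJx$, where $G$ is a Gaussian matrix and $J$ makes $K$ isotropic.
Whether a given point enters $K$ is essentially decided by at most $n^{1/100}$ linear functionals of $G$.
Since $G$ has $n^2$ entries, the functionals of the whole cloud can be nearly orthogonal.
The idea of treating lattice points as constraints in a space of dimension about $n^2$ is borrowed from Klartag's packing theorem~\cite{KlartagPacking}.
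The reduction to few functionals is in the spirit of the junta theorem for norms of De, Nadimpalli, O'Donnell, and Servedio~\cite{DNOS}.

One kind of dependence cannot be removed.
If $K$ is symmetric and a coset is close to its own negative, then its points pair up and only half of the exponent is available.
We show that this is the only obstruction and that it affects a proportion at most $n^{-(1/2-o(1))n}$ of the cosets, which is just enough.

\subsection{Ideas behind the lower bound}

The random slabs, the Poisson witnesses, and the final net of lattices all come from Li and Liu~\cite{LL}.
Their body distinguishes targets at distance about $n^{-1/2}$, which gives about $n^{n/2}$ targets.
To reach $n^{(1-o(1))n}$ targets, we first cut the unit ball by two families of much narrower slabs, leaving a very sparse subset whose boundary varies at scale $n^{-1+O(\eps)}$.
An anticoncentration estimate for arbitrary finite sets shows that this resolution is effective for every lattice, including those with dense sublattices.

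A third family then removes all but an $\eps$-fraction of the body.
A target becomes a hole with probability at least $e^{-(1+O(\eps))V}$, and a second-moment argument produces holes.
Two applications of the convex distance inequality make the failure probability small enough for the net.

\subsection{Organization}

Part~I proves Theorem~\ref{thm:upper}.
Section~\ref{sec:tools} lists the external results, Section~\ref{sec:perturb} constructs the perturbation, Section~\ref{sec:layers} constructs the layered lattice and its clouds, and Section~\ref{sec:upper} combines them.
Part~II proves Theorem~\ref{thm:lower}.
After the preliminaries of Section~\ref{sec:lbtools}, we define the body in Section~\ref{sec:body}, treat a fixed lattice in Sections~\ref{sec:targets} and~\ref{sec:witness}, and conclude in Section~\ref{sec:final}.

\part{Universal upper bounds}

\section{Tools for the upper bound}\label{sec:tools}

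We write $|\cdot|$ for the Euclidean norm, $B$ for the unit ball of $\R^n$, and $\gamma_k$ for the standard Gaussian density on $\R^k$.
The operator and Hilbert--Schmidt norms are $\|\cdot\|$ and $\|\cdot\|_{\HS}$.
The outer unit normal of a convex set is $\nu$, and a \emph{flat} is an affine subspace.

We use the following facts from convex geometry.
Part~(i) is due to Petty~\cite{Petty}, part~(ii) is standard~\cite{BGVV}, and part~(iii) follows from the theorem of Chen~\cite{Chen}.

\begin{lemma}\label{lem:convex}
\leavevmode
\begin{enumerate}
\item Every convex body has a volume-preserving linear image $K$ for which $\int_{\partial K}\nu\nu^{\mathsf T}$ is a multiple of the identity.
\item Let $X$ be a centered log-concave vector in $\R^n$ with identity covariance.
For unit $\theta$, the variable $\ip X\theta$ has density at most $1$, and $\Prb[|\ip X\theta|\ge s]\le Ce^{-cs}$.
If $X$ is uniform on $K$, then $B\subseteq K\subseteq(n+1)B$.
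\item For $X$ as in \textup{(ii)}, $\E(|X|-\sqrt n)^2\le n^{o(1)}$.
\end{enumerate}
\end{lemma}

The next lemma collects Gaussian concentration, Sudakov's inequality, the $L^1$ Poincar\'e inequality (see~\cite{LT} for all three), and Ball's bound~\cite{Ball}.

\begin{lemma}\label{lem:gauss}
Let $Z$ be a standard Gaussian vector in $\R^k$.
\begin{enumerate}
\item If $\dist(E,E')\ge r$, then $\Prb[Z\in E]\,\Prb[Z\in E']\le e^{-r^2/4}$.
If $\phi$ is $L$-Lipschitz, then $\E e^{\phi(Z)}\le e^{\E\phi(Z)+L^2/2}$.
Hence, if $\Prb[Z\in E]=p$, then $\E\dist(Z,E)$ and $|\E[Z\mid Z\in E]|$ are at most $\sqrt{2\log(1/p)}$.
\item A set $E$ with $\E\sup_{a\in E}\ip aZ\le w$ has a $\delta$-net of size at most $\exp(Cw^2/\delta^2)$.
\item $\E|\phi(Z)-\E\phi(Z)|\le C\,\E|\nabla\phi(Z)|$, also for functions of bounded variation.
\item A convex set in $\R^k$ has Gaussian surface area at most $4k^{1/4}$.
\end{enumerate}
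\end{lemma}

For random lattices we need the mean-value formula of Siegel and Rogers~\cite{Siegel,Rogers1955} and the Poisson approximation of Klartag~\cite{KlartagPoisson}.

\begin{theorem}\label{thm:haar}
Let $L\subseteq\R^m$ be a Haar-random lattice of covolume one.
\begin{enumerate}
\item For $k<m$ and measurable $\psi\ge0$, the sum of $\psi$ over linearly independent $k$-tuples in $L$ has mean $\int_{(\R^m)^k}\psi$.
\item If $\vol(E)\le cm$ and $E\cap(-E)=\varnothing$, then $L\cap E$ is within total variation distance $Ce^{-cm}$ of a Poisson process of intensity one on $E$.
\end{enumerate}
\end{theorem}

The conclusion of (ii) holds for $(L+x)\cap E$, with $x$ uniform modulo $L$, for every bounded $E$ of volume at most $cm$.
To see this, apply (ii) to $E-x$ with $x$ uniform in a ball, and let the radius tend to infinity.

Both parts of the paper use Reitzner's version~\cite{Reitzner} of Talagrand's convex distance inequality.

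\begin{theorem}\label{thm:talagrand}
Let $\cA$ and $\cB$ be events for a Poisson process of finite intensity.
Suppose that every configuration $\xi\in\cB$ carries weights $u_z\ge0$, $z\in\xi$, such that $\sum_{z\in\xi}u_z^2\le1$ and $\sum_{z\in\xi\setminus\zeta}u_z\ge s$ for all $\zeta\in\cA$.
Then $\Prb[\cA]\,\Prb[\cB]\le e^{-s^2/4}$.
\end{theorem}

We also use the Mecke formula and the Harris inequality for Poisson processes~\cite{LP}.

\section{The Gaussian perturbation}\label{sec:perturb}

Throughout Part~I, put
\[
  V\coloneqq(1+\sqrt\eps)\,n\log n,\qquad T\coloneqq(\log\log n)^2,\qquad D\coloneqq n^{1/100},\qquad \alpha\coloneqq\exp(-T^{-13}\log n).
\]
Thus $1/\alpha=n^{o(1)}$, while $1/\alpha$ exceeds every fixed power of $e^{T^3}$.
Normalize $K$ to have volume $V$, centroid $0$, and the position of Lemma~\ref{lem:convex}(i).
Let $SV$ be its surface area, let $Z$ be a standard Gaussian vector in $\R^n$, and set
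\[
  \sigma\coloneqq T/S,\qquad J\coloneqq(n\operatorname{Cov}K)^{-1/2},\qquad v_x\coloneqq Jx,\qquad \widehat v_x\coloneqq v_x/|v_x|,\qquad f(x)\coloneqq\Prb[x+\sigma Z\in K].
\]
Then $f/V$ is the log-concave density of $X_K-\sigma Z$, where $X_K$ is uniform on $K$ and independent of $Z$.

\subsection{Smoothing the body}

Let $b(z)\coloneqq\frac1{2V}\int_{\partial K}|\ip\nu z|$.
For a unit vector $z$, the projection of $K$ along $z$ has volume $Vb(z)$.
The function $s\mapsto\vol(K\cap(K+sz))$ is log-concave and has right derivative $-Vb(z)$ at $0$.
Therefore
\begin{equation}\label{eq:b}
  \vol(K\setminus(K+z))\le Vb(z),\qquad \vol(K\cap(K+z))\le Ve^{-b(z)},\qquad \E b(\sigma Z)=T/\sqrt{2\pi}.
\end{equation}

\begin{lemma}\label{lem:smooth}
We have $\|\sigma J\|\le2T/n$, $\ \int f^2\le e^{-T/2}V$, and $\int f\log(1/f)\le9T^2V$.
\end{lemma}

\begin{proof}
By Cauchy--Schwarz and the choice of position, $b(z)\le S|z|/(2\sqrt n)$.
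For unit $\theta$, the density of $\ip{X_K}\theta$ is at most $b(\theta)$, so its variance is at least $1/(12b(\theta)^2)\ge n/(3S^2)$.
This gives the first bound.
By \eqref{eq:b} and Lemma~\ref{lem:gauss}(i),
\[
  \int f^2=\E\vol\bigl(K\cap(K+\sqrt2\sigma Z)\bigr)\le V\exp\bigl(-T/\sqrt\pi+T^2/n\bigr)\le e^{-T/2}V.
\]
For the last bound, let $\Delta\coloneqq V^{-1}\int f\log(1/f)<\infty$ and $r(x)\coloneqq\dist(x,K)$.
A separating hyperplane gives $f\le e^{-r^2/(2\sigma^2)}$, so $V^{-1}\int fr\le\sigma\sqrt{2\Delta}$.
The Brunn--Minkowski inequality gives $\vol(K+sB)\le Ve^{sS}$, so $\int e^{-2Sr}\le2V$.
By Jensen's inequality,
$\Delta\le\log2+2SV^{-1}\int fr\le\log 2+2T\sqrt{2\Delta}$, and hence $\Delta\le9T^2$.
\end{proof}

The convex set $K^+\coloneqq\{f\ge e^{-T^3}\}$ thus carries $f$-mass $(1-o(1))V$ and has volume at most $e^{T^3}V$.
We shall also need a slight thickening of it.
Put
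\[
  U\coloneqq n^{-3}J^{-1}B\qquad\text{and}\qquad K^*\coloneqq K^++U.
\]
Under the density $f/V$, the vector $v_x$ is centered and log-concave, with covariance between $I/n$ and $2I/n$.
By Lemma~\ref{lem:convex}(ii), $JK^+$ has width at least $1/(2\sqrt n)$ in every direction, so by John's theorem it contains a ball of radius $n^{-2}$.
Hence $nU\subseteq K^+-x_0$ for some $x_0\in K^+$.
Also $K^+\subseteq K+\sigma T^2B$, so $|v_x|\le2\sqrt n$ on $K^+$.
It follows that $\vol(K^*+U)\le e^2\vol(K^+)$ and, from the tail bound in Lemma~\ref{lem:convex}(ii), that
\begin{equation}\label{eq:tail}
  \vol\{x\in K^*\colon|\ip{v_x}\theta|\ge s/\sqrt n\}\le e^{-cs}\qquad\text{for }|\theta|=1\text{ and }s\ge(\log n)^2.
\end{equation}

\subsection{Low-dimensional tests}

We now replace the event $x+\sigma Z\in K$ by a test that reads few coordinates of $Z$.
The test accepts most of the event and very rarely accepts wrongly.

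\begin{proposition}\label{prop:tests}
There is a Borel set $\Omega_0\subseteq K^+$ with $\int_{\Omega_0}f=(1-o(1))V$, and for $x\in\Omega_0$ there are a subspace $W_x$ of dimension at most $D$ and a set $E_x\subseteq W_x$, with the following properties.
Let $P_x$ be the orthogonal projection onto $W_x$, let $E_x^+$ be the closed $1/n$-neighborhood of $E_x$ in $W_x$, and put $p(x)\coloneqq\Prb[P_xZ\in E_x]$.
\begin{enumerate}
\item For $x\in\Omega_0$, we have $f(x)\le e^{-T/4}$, $\ (1-\eps)f(x)\le p(x)\le2f(x)$, and $\bigl||v_x|-1\bigr|\le n^{-1/4}$.
\item For $x\in\Omega_0$, we have $\Prb[P_xZ\in E_x^+,\ x+\sigma Z\notin K]\le\alpha$.
\item $\int_{\Omega_0}P_x\dd x\preceq(DTV/n)I$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $K_x\coloneqq(K-x)/\sigma$ and $M_x\coloneqq\int_{\partial K_x}\nu\nu^{\mathsf T}\gamma_n$.
By Fubini's theorem, $\int M_x\dd x=(TV/n)I$.
Let $W_x$ be spanned by the eigenvectors of $M_x$ with eigenvalue at least $1/D$.
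Then $P_x\preceq DM_x$, which gives (iii).
The function $q(w)\coloneqq\Prb[Z\in K_x\mid P_xZ=w]$ is log-concave.
Let $E_x$ consist of the points of $W_x$ whose closed $1/n$-neighborhood lies in the convex set $\{q\ge1-\alpha\}$.
This gives (ii) and $p\le2f$.

\medskip\noindent\emph{Choice of $\Omega_0$.}
Let $h_x$ be the support function of $K_x$, put $\tau\coloneqq T^{-4}$, and define
\[
  \phi_x(z)\coloneqq\sup_{|u|=1}\frac{\ip uz-h_x(u)}{1+|h_x(u)|},\qquad\text{so that}\quad K_x=\{\phi_x\le0\}.
\]
Let $\Omega_0$ be the set of $x\in K^+$ such that
\[
  f(x)\le e^{-T/4},\qquad \bigl||v_x|-1\bigr|\le n^{-1/4},\qquad \tr M_x\le1,\qquad \Prb[\phi_x(Z)\le-\tau/2]\ge(1-\eps/2)f(x).
\]
Each condition removes $f$-mass $o(V)$.
For the first two, use Lemma~\ref{lem:smooth} and Lemma~\ref{lem:convex}(iii).
The third fails on a set of volume at most $TV$, on which we may assume $f\le e^{-T/4}$; it also gives $\dim W_x\le D$.
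For the fourth, note that $h_x\ge-T^2$ on the unit sphere when $x\in K^+$.
If $(1+\tau)z+3\tau T^2B\subseteq K_x$, then for every unit $u$,
\[
  (1+\tau)(\ip uz-h_x(u))\le-\tau h_x(u)-3\tau T^2\le-\tau(1+|h_x(u)|),
\]
and so $\phi_x(z)\le-\tau/2$.
Consequently, by \eqref{eq:b},
\[
  \frac1V\int_{K^+}\Prb[-\tau/2<\phi_x(Z)\le0]\dd x
  \le\Prb[X_K+\tau\sigma Z+3\tau T^2\sigma B\not\subseteq K]\le\tau T+3\tau T^2\sigma S=o(1).
\]
Markov's inequality now handles the fourth condition.

\medskip\noindent\emph{The lower bound on $p$.}
Fix $x\in\Omega_0$.
The supremum of $\ip az$ over the vectors $a=u/(1+|h_x(u)|)$ is at most $1+\dist(z,K_x)$, whose Gaussian mean is at most $T^2$.
By Sudakov's inequality, these vectors have a $\delta$-net of size at most $\sqrt D$, where $\delta^2=CT^4/\log n$.
Let $W'$ be spanned by $W_x$ and this net, and let $\mathcal F$ be the $\sigma$-algebra generated by the projection of $Z$ onto $W'$.
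Put $q'\coloneqq\Prb[Z\in K_x\mid\mathcal F]$.
Since $\phi_x$ is $\delta$-Lipschitz along $W'^\perp$, Lemma~\ref{lem:gauss}(i) gives
\[
  (1-q')\,\Prb[\phi_x(Z)\le-\tau/2\mid\mathcal F]\le\exp\bigl(-\tau^2/(16\delta^2)\bigr)\le\alpha^2 .
\]
Hence $\Prb[\phi_x(Z)\le-\tau/2,\ q'<1-\alpha/2]\le2\alpha$.
Let $P'$ project onto $W'\cap W_x^\perp$.
Its rank is at most $\sqrt D$, so $\tr(P'M_x)\le D^{-1/2}$.
The Poincar\'e inequality in these directions and Cauchy--Schwarz give
\[
  \E|q'-q(P_xZ)|\le C\int_{\partial K_x}|P'\nu|\,\gamma_n\le C\sqrt{\tr M_x\cdot\tr(P'M_x)}\le CD^{-1/4}.
\]
By Lemma~\ref{lem:gauss}(iv), passing from $\{q\ge1-\alpha\}$ to $E_x$ loses Gaussian measure at most $4D^{1/4}/n$.
Therefore
\[
  p(x)\ge(1-\eps/2)f(x)-2\alpha-CD^{-1/4}/\alpha-4D^{1/4}/n\ge(1-\eps)f(x).\qedhere
\]
\end{proof}

\subsection{The random linear map}

A few matrix directions, such as dilations when $K$ is a ball, move all points coherently.
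We exclude them from the perturbation.
For $x\in\Omega_0$, define $\Psi_x\colon\R^{n\times n}\to W_x$ by $\Psi_xH\coloneqq P_xH\widehat v_x$.
For the Hilbert--Schmidt inner product,
\begin{equation}\label{eq:gram}
  \Psi_x\Psi_{x'}^*=\ip{\widehat v_x}{\widehat v_{x'}}P_xP_{x'}.
\end{equation}
Let $\cM\coloneqq\int_{\Omega_0}\Psi_x^*\Psi_x\dd x$.
By \eqref{eq:tail} and Proposition~\ref{prop:tests}(iii),
\[
  \|\cM\|_{\HS}^2=\iint\ip{\widehat v_x}{\widehat v_{x'}}^2\tr(P_xP_{x'})
  \le\frac{C(\log n)^4}n\Bigl\|\int_{\Omega_0}P_x\Bigr\|_{\HS}^2+1\le n^{0.03}.
\]
Let $Q$ be spanned by the eigenvectors of $\cM$ with eigenvalue above $n^{-1/4}$, so that $\dim Q\le n^{0.53}$.
Let $G$ be a standard Gaussian vector of $Q^\perp$, let $\Phi_x$ be the restriction of $\Psi_x$ to $Q^\perp$, and define
\[
  g\coloneqq I+\sigma GJ.
\]
The covariance of $G\widehat v_x$ is $I-R_x$, where $R_x\succeq0$ and $\tr R_x=\sum_H|H\widehat v_x|^2$, summed over an orthonormal basis of $Q$.
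Thus $\int_{\Omega_0}f\tr R_x\le CVn^{-0.47}$, and the set
\[
  \Omega\coloneqq\{x\in\Omega_0\colon\tr R_x\le n^{-1/4}\}
\]
still has $f$-mass $(1-o(1))V$.
For $x,x'\in\Omega$, equation \eqref{eq:gram} gives
\begin{equation}\label{eq:phi-pair}
  \|\Phi_x\Phi_{x'}^*\|\le|\ip{\widehat v_x}{\widehat v_{x'}}|+n^{-1/4}.
\end{equation}
We say that $x\in\Omega$ is \emph{accepted} if $\Phi_xG\in E_x^+$.
The \emph{error set} $\cE_G$ consists of the accepted points with $gx\notin K$.

\begin{lemma}\label{lem:g}
With probability $1-o(1)$, we have $\det g=1+o(1)$ and $\vol(\cE_G)\le\alpha^{1/2}V$.
\end{lemma}

\begin{proof}
Put $N\coloneqq\sigma GJ$.
As $G$ is a conditional expectation of a standard Gaussian matrix, $\E\|G\|\le2\sqrt n$.
So $\|N\|\le n^{-0.4}$ with probability $1-o(1)$, and then $\log\det g=\tr N-\frac12\tr N^2+o(1)$.
The variable $\tr N$ is centered, with variance at most $\|\sigma J\|_{\HS}^2\le4T^2/n$.
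The quadratic form $H\mapsto\tr(\sigma HJ)^2$ has norm at most $4T^2/n^2$, and its trace on $\R^{n\times n}$ is $\|\sigma J\|_{\HS}^2$.
Hence the mean and the variance of $\tr N^2$ are both $o(1)$.

Next, $gx=x+\sigma|v_x|G\widehat v_x$, and the density of $G\widehat v_x$ is at most $\det(I-R_x)^{-1/2}\gamma_n\le2\gamma_n$.
If $x+\sigma Z\in K$ but $x+\sigma|v_x|Z\notin K$, then by convexity one of the two points $x+\sigma(1\pm n^{-1/4})Z$ lies outside $K$.
Proposition~\ref{prop:tests}(ii) and \eqref{eq:b} therefore give
$\E\vol(\cE_G)\le2\alpha\vol(\Omega)+4n^{-1/4}TV\le\alpha^{3/4}V$.
Apply Markov's inequality.
\end{proof}

\section{The layered lattice}\label{sec:layers}

This section constructs a lattice, independent of $G$, almost all of whose cosets sample $\Omega$ well.
Put
\[
  d\coloneqq\lceil20\log\log n\rceil,\qquad m\coloneqq n-d,\qquad h_i\coloneqq\eps/i^2,\qquad \Lambda_v\coloneqq\prod_{i\le d}h_i\Z,
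\]
and let $\mathcal R$ be the box $\{t\in\R^d\colon t_i^2\le2\log(1/h_i)\text{ for all }i\}$.
The \emph{weight} of a height $t$ is $w(t)\coloneqq\prod_ih_i\gamma_1(t_i)$.
On $\mathcal R$ we have $w\ge e^{-O(d\log d)}=e^{-o(T)}$.
Each coset of $\Lambda_v$ has $e^{O(d\log d)}$ points in $\mathcal R$, and their total weight is $\prod_i(1+O(h_i))$, which is within $C\eps$ of $1$.

\subsection{Random horizontal sections}

Let $A$ be a standard Gaussian $d\times n$ matrix independent of $G$, and define the height map $\pi(x)\coloneqq Av_x$.
Let $\vol^t$ be Lebesgue measure on $\pi^{-1}(t)$, normalized so that $\int\vol^t\dd t=\vol$, and put $\mu_t\coloneqq(\prod_ih_i)\vol^t$.
The functions that we must integrate over sections are not log-concave.
We therefore use the second-moment argument for random projections, as in Diaconis and Freedman~\cite{DF}.

\begin{lemma}\label{lem:sample}
Let $\psi$ be a Borel map from $\Omega$ to a Euclidean space with $|\psi|\le n$, and put $I_\psi\coloneqq\iint|\ip{\psi(x)}{\psi(x')}|$.
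With probability $1-o(1)$, for almost every $t\in\mathcal R$,
\[
  \Bigl|\frac1{w(t)}\int_\Omega\psi\dd\mu_t-\int_\Omega\psi\Bigr|\le n^{-1/9}\bigl(1+\sqrt{I_\psi}\bigr).
\]
\end{lemma}

\begin{proof}
Let $F(t)\coloneqq\int\psi\dd\vol^t-\gamma_d(t)\int\psi$.
Its Fourier transform satisfies $\E|\widehat F(\xi)|^2=\iint\ip{\psi(x)}{\psi(x')}k_\xi(x,x')$, where, with $s=|\xi|^2/2$,
\[
  k_\xi(x,x')=e^{-s|v_x-v_{x'}|^2}-e^{-s(1+|v_x|^2)}-e^{-s(1+|v_{x'}|^2)}+e^{-2s}.
\]
If $|\ip{v_x}{v_{x'}}|\le n^{-1/4}$, then $|k_\xi|\le Cn^{-1/4}e^{-s}$.
The other pairs have measure at most $e^{-cn^{1/4}}$ by \eqref{eq:tail}, and they satisfy $|k_\xi|\le4e^{-s|v_x-v_{x'}|^2/4}$.
Since $V\det J\ge\vol(n^{-1/2}B)$, their contribution is at most $\min\{e^{-cn^{1/4}},(Cn/|\xi|)^n\}$.
Taking square roots and integrating over $\xi\in\R^d$ gives $\E\|F\|_\infty\le C^dn^{-1/8}(1+\sqrt{I_\psi})$.
Since $\gamma_d\ge n^{-o(1)}$ on $\mathcal R$, Markov's inequality finishes the proof.
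\end{proof}

Put $\mathsf q\coloneqq\lceil n\log n\rceil$.
Apply the lemma to $p(x)$, to $P_x$, to $\Phi_x^*\Phi_x$, and, for each value of $G$, to $\1_{\cE_G}$.
In all four cases the inner products are nonnegative, so $\sqrt{I_\psi}=|\int\psi|$.
By Fubini's theorem, we may \emph{fix} a matrix $A$, with singular values in $[1,2\sqrt n]$, and a coset $Y$ of $\mathsf q^{-1}\Lambda_v$ with the following two properties.
First, for every $t\in Y\cap\mathcal R$, writing $\cM_t\coloneqq\int_\Omega\Phi_x^*\Phi_x\dd\mu_t$,
\begin{equation}\label{eq:sections}
  (1-2\eps)V\le\frac1{w(t)}\int_\Omega p\dd\mu_t\le3V,\quad
  \Bigl\|\int_\Omega P_x\dd\mu_t\Bigr\|_{\HS}^2\le n^{1.03},\quad
  \|\cM_t\|_{\HS}^2\le n^{0.03},\quad \|\cM_t\|\le n^{-0.09}.
\end{equation}
Second, with probability $1-o(1)$ over $G$,
\begin{equation}\label{eq:error-sections}
  \mu_t(\cE_G)\le2\alpha^{1/2}Vw(t)\qquad\text{for every }t\in Y\cap\mathcal R.
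\end{equation}
Since $\pi(U)$ contains a ball of radius $n^{-3}$, we also have the crude bound
\begin{equation}\label{eq:thicken}
  \mu_t(E)\le n^{4d}\vol(E+U)\qquad\text{for every Borel set $E$ and every }t\in\R^d.
\end{equation}

\subsection{Construction and amplification}

Let $\Lambda_h$ be a Haar-random lattice in $\ker\pi$ of covolume one for $\mu_0$.
Choose $b_i\in\pi^{-1}(h_ie_i)$ independently and uniformly modulo $\Lambda_h$, and put
\[
  \Lambda\coloneqq\Lambda_h+\Z b_1+\dots+\Z b_d,\qquad\text{so that}\quad\det\Lambda=1.
\]
To define a \emph{random coset} $X\coloneqq\Lambda+\omega$, choose $y$ uniformly from a set of representatives of $Y/\Lambda_v$, and then choose $\omega\in\pi^{-1}(y)$ uniformly modulo $\Lambda_h$.
All these choices are independent of $G$.
An event is \emph{negligible} if, with probability $1-o(1)$ over $(G,\Lambda)$, its conditional probability over $X$ is $O(n^{-2n})$.
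Every event of probability at most $n^{-3n}$ is negligible.

The \emph{layers} of $X$ are the sets $X_t\coloneqq X\cap\Omega\cap\pi^{-1}(t)$, for $t\in(y+\Lambda_v)\cap\mathcal R$.
Let $X_\Omega$ be their union, and let $\mu$ be the sum of the corresponding measures $\mu_t|_\Omega$.
Since $p\ge e^{-T^3}/2$, we have $\mu(\Omega)\le10e^{T^3}V=n^{1+o(1)}$.
Call two distinct points of $\Omega$ \emph{correlated} if $|\ip{v_x}{v_{x'}}|>n^{-1/4}$.
By \eqref{eq:tail} and \eqref{eq:thicken},
\begin{equation}\label{eq:correlated}
  (\mu\otimes\mu)\{\text{correlated pairs}\}\le e^{-cn^{1/4}}.
\end{equation}

For an affinely independent tuple $\mathbf x$, let $\Gamma_{\mathbf x}$ be the group generated by its differences.
For a tuple in $X$, its \emph{index} is the index of $\Gamma_{\mathbf x}$ in $\Lambda\cap\operatorname{span}\Gamma_{\mathbf x}$.

\begin{lemma}\label{lem:mean}
Condition on $y$, and let $k\le m/4$.
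\begin{enumerate}
\item The sum of $\psi\ge0$ over affinely independent $k$-tuples in $X_\Omega$ has mean $\int\psi\dd\mu^{\otimes k}$.
\item The probability that some such tuple has index at least $n^{10}$ is at most $n^{-4n}$.
\item The number of nonzero points of $\Lambda$ in a Borel set $E$ has mean $\sum_{t\in\Lambda_v}\mu_t(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a linear projection onto $\ker\pi$.
To $z=(\lambda,\eta)\in\Lambda_h\times\Z^{d+1}$ attach the projection $\bar z$ of $\lambda+\sum_{i\le d}\eta_ib_i+\eta_{d+1}\omega$.
Fix the second components $\eta^1,\dots,\eta^k$.
We claim that the sum of $\psi(\bar z^1,\dots,\bar z^k)$ over all linearly independent tuples with these second components has mean $\int\psi\dd\mu_0^{\otimes k}$.

The claim is invariant under $\operatorname{GL}_k(\Z)$, so we may assume that $\eta^1,\dots,\eta^l$ are linearly independent and the others vanish.
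The tuple is then independent exactly when $\lambda^{l+1},\dots,\lambda^k$ are.
Given $\Lambda_h$, the points $\bar z^1,\dots,\bar z^l$ are independent and uniform modulo $\Lambda_h$, so the sums over $\lambda^1,\dots,\lambda^l$ unfold to integrals.
Theorem~\ref{thm:haar}(i) evaluates the remaining sums, which proves the claim.

Points of $X$ correspond to $\eta_{d+1}=1$, and their affine independence corresponds to linear independence.
This gives (i), and the case $k=1$, $\eta_{d+1}=0$ gives (iii).
A tuple of index $j$ is the image of another independent tuple under an integer matrix $M$ with $|\det M|=j$.
Up to $\operatorname{GL}_k(\Z)$ there are at most $j^k$ such matrices, one for each sublattice of $\Z^k$ of index $j$.
By the claim and a change of variables, each contributes at most $j^{-m}\mu(\Omega)^k$ to the expected count.
Summing over $j\ge n^{10}$ proves (ii).
\end{proof}

Arrange the layers as the leaves of a tree whose nodes of depth $j$ are the initial segments $(t_1,\dots,t_j)$.
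The weight of a node is the total weight of the layers below it.
The next lemma is a form of the squaring argument of Rogers~\cite{Rogers1959} and of the amplification lemmas in \cite{LL,OAI1}.
As in \cite{OAI1}, the losses at successive levels are summable.

\begin{lemma}\label{lem:amplify}
Let $j\le d$ and $\kappa\ge\sqrt n$ satisfy $2^j\kappa\ge10n\log n$, and fix $G$.
Suppose that each node of depth $j$ is declared bad by a rule depending only on the layers below it, and that, for every $y$, it is bad with probability at most $e^{-\kappa}$.
Then, outside a negligible event, the bad nodes of depth $j$ have total weight at most $4\eps$.
\end{lemma}

\begin{proof}
Declare a node of smaller depth bad if it has at least two bad children.
Suppose that the root is not bad.
Then every bad node of depth $j$ is, or lies below, the unique bad child of a node that is not bad.
At depth $i$ these unique children have total weight at most $h_i\prod_{i'}(1+h_{i'})\le2h_i$, and $\sum_i2h_i\le4\eps$.

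It remains to show that the root is bad only on a negligible event.
Given $\Lambda$ and $y$, let $B_u\subseteq\pi^{-1}(y)/\Lambda_h$ be the set of $\omega$ for which the node $u$ is bad, and let $\beta_u$ be its Haar measure.
If $u$ has depth $i$, then changing $b_1,\dots,b_i$ only translates $B_u$.
For siblings $u\ne u'$ of depth $i$, the two translations differ by a nonzero integer multiple of the change in $b_i$.
Hence the mean over $b_i$ of the measure of $B_u\cap B_{u'}$ is $\beta_u\beta_{u'}$.

There are $e^{o(\kappa)}$ triples $(y,u,u')$.
By Markov's inequality, with probability $1-o(1)$ and for all $y$, every node of depth $j$ has $\beta_u\le e^{-3\kappa/4}$, and every shallower node has $\beta_u\le e^{\kappa/4}\max\beta_{u'}^2$, the maximum being over its children.
So the largest value of $e^{\kappa/4}\beta_u$ is at least squared at each step up the tree, and $\beta_{\mathrm{root}}\le e^{-2^j\kappa/2}\le n^{-2n}$.
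\end{proof}

\subsection{Good layers and the cloud}

Let $\ell\coloneqq c_0n$, where $c_0\le1/10$ is small enough for Theorem~\ref{thm:haar}(ii) to apply to sets of volume $2\ell$, and let $k_0\coloneqq\lceil(\log n)^2\rceil$.
Order each section $\Omega\cap\pi^{-1}(t)$ by decreasing $p$, and cut it into consecutive \emph{cells} of $\mu_t$-measure $\ell$, discarding a remainder of smaller measure.
Group consecutive cells into \emph{blocks} of $k_0$ cells, the last block being possibly shorter.
Since $k_0\ell\sup p\le2k_0\ell e^{-T/4}=o(w(t)V)$, the ordering and \eqref{eq:sections} give, in each layer,
\begin{equation}\label{eq:cells}
  \sum_{\text{cells}}\ell\inf p\ge(1-3\eps)w(t)V,\qquad
  \sum_{\text{cells}}\ell\sup p\le\sum_{\text{blocks}}k_0\ell\sup p\le4w(t)V.
\end{equation}

Call a finite set $F\subseteq\Omega$ \emph{regular} if it is affinely independent, if $\|\sum_{x\in F}P_x\|_{\HS}^2\le n^{1.1}$, and if the block matrix $\Xi_F\coloneqq(\1_{x\ne x'}\Phi_x\Phi_{x'}^*)_{x,x'\in F}$ has norm at most $n^{-1/100}$.
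Subsets of regular sets are regular.
A layer is \emph{good} if one can select $\lceil(1-\eps)\ell\rceil$ of its points in each cell so that the points selected in any one or two cells of a block form a regular set.

\begin{lemma}\label{lem:good-layer}
For every $y$, each layer fails to be good with probability at most $\exp(-n/(\log n)^6)$.
\end{lemma}

\begin{proof}
Let $F$ be a Poisson process of intensity $\mu_t$ on the union of one or two cells.
We first show that $F$ is regular with probability $1-o(1)$.
It is almost surely affinely independent when $\#F\le m$.
By \eqref{eq:sections}, $\E\|\sum_FP_x\|_{\HS}^2\le2\ell D+n^{1.03}$.
Let $\mathcal N\preceq\cM_t$ be the integral of $\Phi_x^*\Phi_x$ over the cells.
In the expansion of $\tr\Xi_F^4$, a closed walk visits four, three, or two distinct points.
The Mecke formula, \eqref{eq:phi-pair}, \eqref{eq:correlated}, and \eqref{eq:sections} give, in this order of terms,
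\[
  \E\tr\Xi_F^4\le\tr\mathcal N^4+2\|\mathcal N\|\tr\mathcal N^2+\bigl(9n^{-1/2}\tr\mathcal N^2+De^{-cn^{1/4}}\bigr)\le3n^{-0.06}.
\]
So $F$ is regular with probability $1-o(1)$, by Markov's inequality.

Apply Theorem~\ref{thm:talagrand} with the constant weight $(3\ell)^{-1/2}$ and with $\cA$ the family of regular sets.
The probability that $\#F\le3\ell$ and that $F$ cannot be made regular by deleting at most $\eps\ell/(4k_0)$ points is at most $2\exp(-c\eps^2n/k_0^2)$.
Except with probability $e^{-c\eps^2n}$, each cell contains between $(1-\eps/2)\ell$ and $3\ell/2$ points.
By Theorem~\ref{thm:haar}(ii), these statements transfer to $X_t$ with an additional error $Ce^{-cm}$.
There are $n^{o(1)}$ cells, and each lies in at most $k_0$ of the unions considered.
Take a union bound and make all the deletions.
\end{proof}

The \emph{cloud} $\cC$ of $X$ is the set of points selected in all good layers, by a fixed rule that does not involve $G$.
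It is a union of $n^{o(1)}$ regular sets.
Therefore
\begin{equation}\label{eq:cloud}
  \#(\cC\cap\mathcal H)\le(1+\dim\mathcal H)\,n^{o(1)}\ \text{ for every flat }\mathcal H,\qquad
  \Bigl\|\sum_{x\in\cC}P_x\Bigr\|_{\HS}^2\le n^{1.1+o(1)}.
\end{equation}
On the points selected in one block, the matrix $(\Phi_x\Phi_{x'}^*)$ has norm at most $1+k_0n^{-1/100}\le2$.
Summing over blocks with \eqref{eq:cells}, we obtain
\begin{equation}\label{eq:weighted}
  \sum_{x\in\cC}p(x)|\Phi_xH|^2\le\frac{C\|H\|_{\HS}^2}{\log n}\qquad\text{for every }H\in Q^\perp.
\end{equation}
Write $p(F)\coloneqq\sum_{x\in F}p(x)$.
The cloud has almost the full mass $V$, and its erroneous points can be confined to a short list of light sets.

\begin{proposition}\label{prop:cloud}
There is a family $\mathscr F$ of $e^{o(V)}$ subsets of $\cC$, not depending on $G$, such that $p(F)\le C\eps V$ for all $F\in\mathscr F$ and the following holds outside a negligible event.
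We have $p(\cC)\ge(1-C\eps)V$, and $\cC\cap\cE_G$ is contained in a member of $\mathscr F$.
\end{proposition}

\begin{proof}
Since $2^d\ge(\log n)^{13}$, the bound on $p(\cC)$ follows from Lemma~\ref{lem:good-layer}, Lemma~\ref{lem:amplify} with $j=d$, and \eqref{eq:cells}.

Now let $j\coloneqq\lceil20\log T\rceil$ and $r\coloneqq\lceil\eps\ell\rceil$.
There are $L=e^{O(j\log j)}=(\log n)^{o(1)}$ nodes of depth $j$.
A member of $\mathscr F$ is formed as follows.
Choose nodes of depth $j$ of total weight at most $4\eps$, and take all points of $\cC$ below them.
For each other node of depth $j$, choose a flat spanned by fewer than $r$ points of $\cC$, and take the points of $\cC$ that lie below the node and in the flat.
Such a flat contains at most $\eps\ell$ selected points of each cell, so $p(F)\le C\eps V$ by \eqref{eq:cells}.
Also $\log\#\mathscr F\le L+Lr\log(e\mu(\Omega)/r)=O(LnT^3)=o(V)$.

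Fix $G$ satisfying \eqref{eq:error-sections}.
Declare a node of depth $j$ bad if the layers below it contain $r$ affinely independent points of $\cE_G$.
By Lemma~\ref{lem:mean}(i), this has probability at most $(3\alpha^{1/2}V)^r/r!\le\alpha^{r/4}$.
Since $2^j\ge T^{13.8}$, Lemma~\ref{lem:amplify} applies with $\kappa=\frac r4\log(1/\alpha)$.
Its conclusion places $\cC\cap\cE_G$ in a member of $\mathscr F$.
\end{proof}

\subsection{Correlated pairs}

For $(\log n)^2\le s\le n^{0.9}$, define the sets of popular sums and popular differences
\[
  \cQ_\pm(s)\coloneqq\bigl\{z\colon\vol\bigl(K^*\cap(z\mp K^*)\bigr)\ge e^{-s}\vol(K^*)\bigr\}.
\]
They are convex by the Brunn--Minkowski inequality.
By \eqref{eq:thicken},
\begin{equation}\label{eq:unpopular}
  \mu(z\mp\Omega)\le e^{-s/2}\qquad\text{whenever }z\notin\cQ_\pm(s).
\end{equation}

\begin{lemma}\label{lem:popular}
In this range, $\vol(\cQ_\pm(s)+U)\le(Cs/n)^{n/2}$.
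\end{lemma}

\begin{proof}
Put $L\coloneqq K^*+U$ and $\cQ\coloneqq\cQ_\pm(s)+U$.
For $z\in\cQ$ we have $\vol(L\cap(z\mp L))\ge e^{-s-2}\vol(L)$.
Let $B_0$ and $\rho B_0$ be the centered balls with the volumes of $L$ and $\cQ$.
The Riesz rearrangement inequality~\cite[Theorem~3.7]{LiebLoss} states that $\int_{\cQ}\1_L*\1_{\pm L}\le\int_{\rho B_0}\1_{B_0}*\1_{B_0}$.
For $z$ outside $\frac\rho2B_0$, the lens $B_0\cap(z+B_0)$ has volume at most $e^{-n\rho^2/32}\vol(B_0)$.
Hence $e^{-s-2}\le2^{-n}+e^{-n\rho^2/32}$, so $\rho^2\le Cs/n$.
Finally, $\vol(L)\le n^2$.
\end{proof}

Call $X$ \emph{resonant} if two distinct points of $X_\Omega$ have their sum in $\cQ_+(n^{2\eps})$.
By Lemma~\ref{lem:mean}(i), \eqref{eq:thicken}, and Lemma~\ref{lem:popular},
\begin{equation}\label{eq:resonant}
  \Prb[X\text{ is resonant}]\le n^{-(1/2-2\eps)n}.
\end{equation}

\begin{proposition}\label{prop:pairs}
Outside a negligible event, $\cC$ has a subset $\cC'$ without correlated pairs such that $p(\cC')\ge p(\cC)-n$ if $X$ is not resonant, and $p(\cC')\ge\frac12p(\cC)-n$ if $X$ is resonant.
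\end{proposition}

\begin{proof}
Put $s\coloneqq n^{0.9}$, $r\coloneqq\lceil n^{0.8}\rceil$, and $r'\coloneqq\lceil n^{1-\eps}\rceil$.

\medskip\noindent\emph{Excluded configurations.}
Let $E\coloneqq U\cup\cQ_-(s)\cup(\cQ_+(s)-\cQ_+(s))$.
Lemma~\ref{lem:popular}, the Rogers--Shephard bound $\vol(L-L)\le4^n\vol(L)$ for convex $L$, and the inclusion $U\subseteq n^{-2}K$ give $\vol(E+U)\le e^{-n}$.
Only $n^{O(d)}$ heights in $\Lambda_v$ meet $E$.
By Lemma~\ref{lem:mean}(iii) and \eqref{eq:thicken}, we may therefore assume that
\begin{equation}\label{eq:no-short}
  \Lambda\cap E=\{0\}.
\end{equation}

Let $\mathbf x=(x_0,x_1,\dots)$ be an affinely independent tuple of at most $2r$ points of $\Omega$ with $\Gamma_{\mathbf x}\cap U=\{0\}$.
Let $\mathcal Z$ be the set of vectors $z$ with $|v_z|\le5$ that lie in $j^{-1}\Gamma_{\mathbf x}$ for some positive integer $j<n^{10}$.
A packing argument gives $\#\mathcal Z\le n^{Cr}$.
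Define
\[
  \cB(\mathbf x)\coloneqq\bigcup_{z\in\mathcal Z\setminus\cQ_-(s)}(z+\Omega)\ \cup\bigcup_{z\in(2x_0+\mathcal Z)\setminus\cQ_+(s)}(z-\Omega).
\]
This set depends only on $\mathbf x$, and $\mu(\cB(\mathbf x))\le e^{-s/3}$ by \eqref{eq:unpopular}.
By Lemma~\ref{lem:mean}, \eqref{eq:correlated}, and \eqref{eq:unpopular}, except with probability $n^{-3n}$, no affinely independent tuple in $X_\Omega$ is of one of the following types:
\begin{enumerate}[label=(\alph*)]
\item $r$ correlated pairs;
\item at most $m/4$ points, with index at least $n^{10}$;
\item a tuple $\mathbf x$ as above, followed by $r$ points of $\cB(\mathbf x)$;
\item two points with sum $z\notin\cQ_+(n^{2\eps})$, followed by $r'$ points of $z-\Omega$.
\end{enumerate}

\medskip\noindent\emph{Reduction to a matching.}
We may assume that $\cC$ contains a correlated pair.
Take a maximal family of disjoint correlated pairs in $\cC$ whose union $\mathbf x=(x_0,x_1,\dots)$ is affinely independent.
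By (a), it has fewer than $r$ members.
Let $\mathcal H$ be the flat spanned by $\mathbf x$, and let $\Lambda_{\mathcal H}\coloneqq\Lambda\cap(\mathcal H-x_0)$.
Delete from $\cC$ the points of $\mathcal H$, the points $x$ for which $x-x_0$ is not primitive in $\Lambda/\Lambda_{\mathcal H}$, and the points of $\cB(\mathbf x)$.
Adding $i$ points of the second kind to $\mathbf x$, independently, yields index at least $2^i$.
So by (b) and (c), each of the three kinds lies in a flat of dimension at most $3r$.
By \eqref{eq:cloud}, we have deleted at most $n^{0.8+o(1)}$ points.

Let $x,x'$ be a remaining correlated pair.
By maximality, $x-x_0$ and $x'-x_0$ are parallel in $\Lambda/\Lambda_{\mathcal H}$.
Being primitive, they agree up to sign.
Hence $x-x'$ or $x+x'-2x_0$ belongs to $\Lambda_{\mathcal H}$, and by (b) it belongs to $\mathcal Z$.
Since $x\notin\cB(\mathbf x)$, we get $x-x'\in\cQ_-(s)$ or $x+x'\in\cQ_+(s)$.
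By \eqref{eq:no-short}, the first alternative is impossible, and all remaining correlated pairs have the same sum $z$.
In particular, they form a matching.

If $X$ is resonant, delete from each pair the point with the smaller value of $p$.
Otherwise $z\notin\cQ_+(n^{2\eps})$, so by (d) the matched points lie in a flat of dimension at most $r'+1$.
There are at most $n^{1-\eps+o(1)}$ of them, and we delete them all.
\end{proof}

\section{Proof of the universal upper bound}\label{sec:upper}

We now use the randomness of $G$ to obtain the Poisson exponent.

\begin{proposition}\label{prop:poisson}
Fix $X$, and let $F\subseteq\cC$ contain no correlated pair.
Then
\[
  \Prb_G[\text{no point of $F$ is accepted}]\le\exp\bigl(-p(F)+C\eps V\bigr).
\]
\end{proposition}

\begin{proof}
By \eqref{eq:cells}, $p(F)\le5V$.
Let $\mathcal W\coloneqq\bigoplus_{x\in F}W_x$ and $\Phi\coloneqq(\Phi_x)_{x\in F}\colon Q^\perp\to\mathcal W$, and define $\Psi$ in the same way.
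By \eqref{eq:gram} and \eqref{eq:cloud},
\[
  \|\Psi\Psi^*-I\|_{\HS}^2\le2n^{-1/2}\Bigl\|\sum_{x\in F}P_x\Bigr\|_{\HS}^2\le n^{0.7}.
\]
The covariance $\Phi\Phi^*$ of $\Phi G$ differs from $\Psi\Psi^*$ by a semidefinite operator of rank at most $n^{0.53}$.
By interlacing, its eigenvalues satisfy $\sum_i\min\{1,(\lambda_i-1)^2\}\le3n^{0.7}$.
Let $\mathcal W_1$ be spanned by the eigenvectors with $|\lambda_i-1|>\eps/4$, so that $\dim\mathcal W_1=O(n^{0.7})$, and let $\mathcal W_2\coloneqq\mathcal W_1^\perp$.
Write $\Phi G=a+Y_2$, with independent components $a\in\mathcal W_1$ and $Y_2\in\mathcal W_2$.

We first show that $a$ has little effect.
We have $a=\Phi H$, where $H$ is the orthogonal projection of $G$ onto $\Phi^*\mathcal W_1$.
Except with probability $e^{-9V}$, we have $\|H\|_{\HS}^2\le40V$.
Fix such a value of $H$.
By \eqref{eq:weighted}, the points with $|a_x|>T^{-2}$ have total mass at most $CT^4V/\log n=o(V)$.
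For every other point, Jensen's inequality and Lemma~\ref{lem:gauss}(i) give
\[
  \Prb[a_x+P_xZ\in E_x]\ge p(x)\exp\Bigl(-|a_x|\sqrt{2\log(1/p(x))}-|a_x|^2/2\Bigr)=(1-o(1))\,p(x).
\]

Let $Z_1$ and $Z_2$ be independent standard Gaussian vectors of $\mathcal W_1$ and $\mathcal W_2$.
The $W_x$-components of $Z_1+Z_2$ are independent, so $a+Z_1+Z_2$ avoids every $E_x$ with probability at most $e^{-p(F)+o(V)}$.
This event occurs whenever $a+Z_2$ avoids every $E_x^+$ and $|Z_1|\le1/n$.
Since $\Prb[|Z_1|\le1/n]\ge e^{-o(V)}$, we obtain
\[
  \Prb[(a+Z_2)_x\notin E_x^+\text{ for all }x\in F]\le e^{-p(F)+o(V)}.
\]
Finally, let $\varrho$ be the density of $Y_2$ with respect to $Z_2$, and put $u\coloneqq1/\eps-1$.
Taking the product over the eigenvalues on $\mathcal W_2$,
\[
  \E\varrho(Z_2)^{1/\eps}=\prod_i\lambda_i^{-u/2}\bigl(1-u(\lambda_i-1)\bigr)^{-1/2}\le\exp\Bigl(C\eps^{-2}\sum_i(\lambda_i-1)^2\Bigr)=e^{o(V)}.
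\]
By H\"older's inequality, $a+Y_2$ avoids every $E_x^+$ with probability at most $e^{-(1-\eps)p(F)+o(V)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Put $K'\coloneqq g^{-1}K$.
Suppose that $X\cap K'=\varnothing$ and that the conclusions of Propositions~\ref{prop:cloud} and~\ref{prop:pairs} hold.
Every accepted point of $\cC'$ then lies in $\cE_G$.
So, for some $F\in\mathscr F$, no point of $\cC'\setminus F$ is accepted.
The set $\cC'$, the lower bound on $p(\cC')$, and the family $\mathscr F$ do not involve $G$.
By Proposition~\ref{prop:poisson}, a union bound over $\mathscr F$, and \eqref{eq:resonant}, the event that we have supposed has probability at most
\[
  e^{-(1-C\eps)V}+n^{-(1/2-2\eps)n}\,e^{-(1/2-C\eps)V}\le n^{-(1+\eps)n},
\]
because $V=(1+\sqrt\eps)n\log n$ and $\eps$ is small.
By Markov's inequality and Lemma~\ref{lem:g}, we can fix $G$ and $\Lambda$ such that $\det g=1+o(1)$ and
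\[
  \Prb_X[X\cap K'=\varnothing]\le n^{-(1+\eps/2)n}+O(n^{-2n})<\mathsf q^{-n}.
\]

We finish with Rogers' completion argument.
The law of $X$ is invariant under the $\mathsf q^n$ translations by $\mathsf q^{-1}\Lambda/\Lambda$.
Hence some translate of $\mathsf q^{-1}\Lambda$ lies in $K'+\Lambda$, and after translating $K'$ we may assume that $\mathsf q^{-1}\Lambda\subseteq K'+\Lambda$.
Iteration and convexity give $\mathsf q^{-j}\Lambda\subseteq(1+\mathsf q^{-1}+\dots+\mathsf q^{1-j})K'+\Lambda$ for all $j$.
By compactness, $\frac{\mathsf q}{\mathsf q-1}K'+\Lambda=\R^n$.
Therefore
\[
  \theta_L(K)=\theta_L(K')\le\Bigl(\frac{\mathsf q}{\mathsf q-1}\Bigr)^n\frac V{\det g}=(1+\sqrt\eps+o(1))\,n\log n .
\]
All estimates are uniform in $K$, and $\eps$ can be arbitrarily small.
\end{proof}

\part{Worst-case lower bounds}

This part shares only Theorem~\ref{thm:talagrand} and the basic notation with Part~I.
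All parameters are defined afresh, and $0<\eps<10^{-3}$.

\section{Tools for the lower bound}\label{sec:lbtools}

Let $\gamma$ be the standard Gaussian measure on $\R^n$, and let $F(t)\coloneqq\gamma\{g\colon|g_1|>t\}$.
For $t\ge1$ and $0\le s\le t$,
\begin{equation}\label{eq:mills}
  \frac ct\,e^{-t^2/2}\le F(t)\le e^{-t^2/2}\qquad\text{and}\qquad F(t+s)\ge e^{-3ts}F(t).
\end{equation}
Put $\mathfrak d(x,x')\coloneqq\min\{|x-x'|,|x+x'|\}$.
If $x,x'\in B$ and $\mathfrak d(x,x')\ge\rho$, then $|x\pm x'|^2\le4-\rho^2$.
Considering $\ip g{x\pm x'}$, we obtain
\begin{equation}\label{eq:two-caps}
  \gamma\{g\colon|\ip gx|>s,\ |\ip g{x'}|>s\}\le2\exp\bigl(-s^2/2-s^2\rho^2/8\bigr).
\end{equation}

We need the correlation inequality of Khatri~\cite{Khatri} and \v Sid\'ak~\cite{Sidak}.

\begin{theorem}\label{thm:sidak}
If $\gamma'$ is a centered Gaussian measure, $L$ is a symmetric convex set, and $S$ is a symmetric slab, then $\gamma'(L\cap S)\ge\gamma'(L)\gamma'(S)$.
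\end{theorem}

A \emph{target} for a lattice $\Lambda$ is a point $y\in\R^n/\Lambda$, viewed as a subset of $\R^n$.
We give the torus its Haar probability measure and write $\|y\|\coloneqq\min_{x\in y}|x|$.
For a random target, $\#(y\cap E)$ has mean $\vol(E)/\det\Lambda$.
If some target misses $K$, then $\Lambda+K\ne\R^n$.

\section{The random convex body}\label{sec:body}

Define three thresholds and three rates by
\[
  (t_1,a_1)\coloneqq(n^{\eps},\,n^{1-3\eps}),\qquad (t_2,a_2)\coloneqq(n^{8\eps},\,n^{1-17\eps}),\qquad (t_3,a_3)\coloneqq(n^{1/2-4\eps},\,\log(1/\eps)).
\]
Put $M_i\coloneqq a_i/F(t_i)$, and let $\mu_i$ be the restriction of $M_i\gamma$ to $\{|g|\le1.01\sqrt n\}$.
The restriction changes the measure of any set by at most $e^{-cn}$.
Let $\Pi_1,\Pi_2,\Pi_3$ be independent Poisson processes with these intensities.
A normal $g\in\Pi_i$ \emph{cuts} $x$ if $|\ip gx|>t_i$, and $x$ \emph{survives} $\Pi_i$ if no normal in $\Pi_i$ cuts it.
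Define
\[
  K_0\coloneqq\{x\in B\colon x\text{ survives }\Pi_1\text{ and }\Pi_2\},\qquad K\coloneqq\{x\in K_0\colon x\text{ survives }\Pi_3\}.
\]
Both are origin-symmetric convex bodies containing $n^{-1/2}B$.

By \eqref{eq:mills}, $F(t_i/|x|)/F(t_i)\ge1-6t_i^2\log(1/|x|)$ for $x\in B$.
Since $a_it_i^2\le n^{1-\eps}$,
\begin{equation}\label{eq:survive}
  e^{-a_i}\le\Prb[x\text{ survives }\Pi_i]\le(1+o(1))\,e^{-a_i}|x|^{-6n^{1-\eps}}\qquad\text{for }x\in B.
\end{equation}
Let $v_0\coloneqq e^{-a_1-a_2}\vol(B)$, and let $\Sigma$ be the shell $\{1-10(\log n)/n\le|x|\le1\}$.
On $\Sigma$, the two sides of \eqref{eq:survive} are asymptotically equal.
Polar integration gives
\begin{equation}\label{eq:volumes}
  \E\vol(K_0)=(1+o(1))v_0,\quad \E\vol(K_0\setminus\Sigma)\le n^{-9}v_0,\quad \E\int_{K_0}|x|^{-0.9n}\dd x\le11v_0,\quad \E\vol(K)\ge\eps v_0.
\end{equation}

Put $r_i\coloneqq n^\eps/(a_it_i)$ for $i=1,2$, so that $r_1=n^{-1+3\eps}$ and $r_2=n^{-1+10\eps}$.
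The next lemma says that, beyond distance $r_i$, a survivor usually has either no surviving neighbor or very many.
It assumes nothing about the size or structure of the set of candidates, which is why it applies to all lattices.

\begin{lemma}\label{lem:anti}
Let $i\in\{1,2\}$ and $x\in\Sigma$, and let $S\subseteq\Sigma$ be a finite set with $r_i\le|x'-x|\le1/t_i$ for all $x'\in S$.
Given that $x$ survives $\Pi_i$, the probability that between $1$ and $n^3$ points of $S$ survive $\Pi_i$ is at most $n^{-\eps/3}$.
\end{lemma}

\begin{proof}
We drop the index $i$.
Splitting $S$ into $O(\log n)$ classes, it suffices to prove the bound $Cn^{-\eps/2}\log n$ when $\rho\le|x'-x|\le2\rho$ on $S$, for some $\rho\in[r,1/t]$.

Let $\cO\coloneqq\{g\colon t-\rho\le\ip gx\le t\}$ and $R\coloneqq\mu(\cO)$.
Since $t\rho\le1$, we have $R\ge cat\rho\ge cn^\eps$.
The conditioning does not affect the process on $\cO$.
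For $x'\in S$, we have $\ip x{x'}/|x|^2=1+O(\rho^2+(\log n)/n)$, and $t(\rho^2+(\log n)/n)\le2\rho$.
Hence, given any value of $\ip gx$ in $[t-\rho,t]$, the Gaussian variable $\ip g{x'}$ has mean at least $t-C\rho$ and standard deviation at least $\rho/2$.
So the normals in $\cO$ that cut $x'$ have measure at least $cR$.

Add an independent Poisson process on $\cO$ of intensity $(C(\log n)/R)\mu$.
For large $C$, it cuts any $n^3$ prescribed points of $S$ with probability at least $1/2$.
Let $N$ and $N'\le N$ be the numbers of survivors in $S$ before and after the addition.
Then
\[
  \tfrac12\Prb[1\le N\le n^3]\le\Prb[N\ge1]-\Prb[N'\ge1].
\]
The right side is at most the total variation distance between the two processes.
This equals the distance between Poisson variables with means $R$ and $R+C\log n$, which is at most $C(\log n)/\sqrt R$.
\end{proof}

\section{Fixed lattices and good targets}\label{sec:targets}

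Put
\[
  V\coloneqq(1-\sqrt\eps)\,n\log n,\qquad \Delta\coloneqq\eps v_0/V,\qquad \theta\coloneqq n^{-\eps},\qquad \delta\coloneqq n^{-1/2+5\eps}.
\]
In this section and the next, fix a lattice with $\det\Lambda\ge\Delta$.
Since $\vol(B)/\Delta=e^{o(n)}$,
\begin{equation}\label{eq:small-ball}
  \text{the set }\{y\colon\|y\|\le\rho\}\text{ has measure at most }(2\rho)^n.
\end{equation}
For $x\in B$, let $\cO_x\coloneqq\{g\colon|\ip gx|>t_2-2\delta\sqrt n\}$.
Whether a point within distance $\delta$ of $x$ survives $\Pi_2$ depends only on $\Pi_2\cap\cO_x$.
By \eqref{eq:mills} and \eqref{eq:two-caps}, if $\mathfrak d(x,x')\ge\theta$, then
\begin{equation}\label{eq:local-overlap}
  \mu_2(\cO_x\cap\cO_{x'})\le Cn\exp(2n^{13\eps}-n^{14\eps}/9)\le e^{-n^\eps}.
\end{equation}

Write $\cC_y\coloneqq y\cap K_0$.
A point of $\cC_y$ is \emph{isolated} if no point of $\cC_y$ has distance from it in $[r_1,\theta]$.
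The target $y$ is \emph{good} if the following hold:
\begin{enumerate}[label=(G\arabic*)]
\item $\cC_y\subseteq\Sigma$ and $\#\cC_y\le(1+\eps)V/\eps$;
\item at most $\eps^{-3}e^{a_2}V$ points of $y\cap\Sigma$ survive $\Pi_1$;
\item $\|2y\|>\theta$, and all but at most $n^{1-\eps/4}$ points of $\cC_y$ are isolated;
\item $\Pi_2\cap\cO_x\cap\cO_{x'}=\varnothing$ whenever $x,x'\in\cC_y$ and $\mathfrak d(x,x')\ge\theta$.
\end{enumerate}

\begin{lemma}\label{lem:good-target}
Over the choice of $\Pi_1$, $\Pi_2$, and a random target, the target is good with probability at least $\eps/2$.
\end{lemma}

\begin{proof}
By \eqref{eq:volumes}, $\E\#\cC_y\le(1+o(1))V/\eps$.
Markov's inequality shows that (G1) fails with probability at most $1/(1+\eps)+o(1)$, and that (G2) fails with probability at most $2\eps^2$.

By \eqref{eq:small-ball}, $\|2y\|>\theta$ with probability $1-o(1)$.
Condition on $y$ and $\Pi_2$.
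For $x\in y\cap\Sigma$, apply Lemma~\ref{lem:anti} with $i=1$ to the points of $y\cap\Sigma$ that survive $\Pi_2$ and have distance from $x$ in $[r_1,\theta]$.
It follows that the number of nonisolated points, counted only when (G1) holds, has mean at most $n^{-\eps/3}\E\#\cC_y=o(n^{1-\eps/4})$.
So (G1) holds and (G3) fails with probability $o(1)$.

Consider the points of $y\cap B$ that survive $\Pi_1$ and are cut by at most one normal of $\Pi_2$.
Their number has mean at most $(1+a_2)\E\#\cC_y\le n^2$, so it is at most $n^3$ with probability $1-o(1)$.
Suppose that this holds and that $g\in\Pi_2$ violates (G4).
After $g$ is removed, $\cC_y$ has at most $n^3$ points, and $g\in\cO_x\cap\cO_{x'}$ for two of them with $\mathfrak d(x,x')\ge\theta$.
By the Mecke formula and \eqref{eq:local-overlap}, the expected number of such $g$ is at most $n^6e^{-n^\eps}$.
\end{proof}

For a good target, choose a maximal set $\cC_y^*$ of isolated points with mutual distances above $\theta$.
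Every isolated point is then within $r_1$ of a member of $\cC_y^*$, and distinct members have $\mathfrak d$-distance at least $\theta$ by (G3).
Put $k\coloneqq\lceil n\sqrt{\log n}\rceil$.
An ordered pair $(y,y')$ of good targets is \emph{entangled} if at least $k$ points of $\cC_y^*$ are within $\mathfrak d$-distance $\delta$ of $\cC_{y'}$.

\begin{lemma}\label{lem:entangled}
If $\|y+y'\|\ge r_2$ and $\|y-y'\|\ge r_2$, then $(y,y')$ is entangled with probability at most $n^{-2n}$.
\end{lemma}

\begin{proof}
Condition on $\Pi_1$, and assume (G2) for $y$.
For $x\in y\cap\Sigma$, let $S_x$ be the set of points of $(y'\cup-y')\cap\Sigma$ that survive $\Pi_1$ and lie within distance $\delta$ of $x$.
Let $\cB_x$ be the event that $x$ and between $1$ and $n^3$ points of $S_x$ survive $\Pi_2$.
It depends only on $\Pi_2\cap\cO_x$.
Since $\delta\le1/t_2$, Lemma~\ref{lem:anti} gives $\Prb[\cB_x]\le2e^{-a_2}n^{-\eps/3}$.

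If the pair is entangled, then there are points $x_1,\dots,x_k\in y\cap\Sigma$ that survive $\Pi_1$ and have mutual $\mathfrak d$-distances at least $\theta$, such that every $\cB_{x_j}$ occurs and $\Pi_2$ misses $\cO\coloneqq\bigcup_{i\ne j}\cO_{x_i}\cap\cO_{x_j}$.
Given that $\Pi_2$ misses $\cO$, the events $\cB_{x_j}$ are independent.
So, for fixed points, the probability is at most $e^{k\mu_2(\cO)}\prod_j\Prb[\cB_{x_j}]$, and $e^{k\mu_2(\cO)}\le2$ by \eqref{eq:local-overlap}.
Summing over the choices allowed by (G2) gives
\[
  \frac2{k!}\bigl(2\eps^{-3}Vn^{-\eps/3}\bigr)^k\le n^{-\eps k/4}\le n^{-2n}.\qedhere
\]
\end{proof}

Call $(\Pi_1,\Pi_2)$ \emph{favorable} if the good targets have measure at least $\eps/4$, the entangled pairs have measure at most $n^{-(1-11\eps)n}$, and
\[
  \int_{K_0}|x|^{-0.9n}\dd x\le nv_0,\qquad \#\Pi_1\le2M_1,\qquad \#\Pi_2\le2M_2 .
\]
By Lemma~\ref{lem:good-target}, the first condition has probability at least $\eps/4$.
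By Lemma~\ref{lem:entangled} and \eqref{eq:small-ball}, the entangled pairs have mean measure at most $2(2r_2)^n+n^{-2n}$.
With \eqref{eq:volumes}, the other conditions therefore hold with probability $1-o(1)$, and
\begin{equation}\label{eq:favorable}
  \Prb[(\Pi_1,\Pi_2)\text{ is favorable}]\ge\eps/5.
\end{equation}

\section{Poisson witnesses and concentration}\label{sec:witness}

We first use the third family to create a hole in a favorable body.

\begin{proposition}\label{prop:holes}
Fix a favorable pair $(\Pi_1,\Pi_2)$ and a set $\mathcal Y$ of good targets of measure at least $\eps/8$.
With probability at least $1-e^{-n^4}$, there is $y\in\mathcal Y$ such that no point of $\cC_y$ survives $\Pi_3$.
\end{proposition}

\begin{proof}
By \eqref{eq:two-caps}, if $\mathfrak d(x,x')\ge\delta$, then
\begin{equation}\label{eq:third-overlap}
  \mu_3\{g\colon g\text{ cuts both $x$ and $x'$}\}\le n\exp(-n^{2\eps}/8)\le e^{-2n^\eps}.
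\end{equation}

\medskip\noindent\emph{Slots.}
Fix $y\in\mathcal Y$.
For $x\in\cC_y^*$, a normal with $|\ip gx|>t_3+2r_1\sqrt n$ cuts every point within $r_1$ of $x$.
Since $t_3r_1\sqrt n=n^{-\eps}$, these normals have measure $a_3-o(1)$ by \eqref{eq:mills}.
Choose among them a \emph{slot} of measure $a_3-\eps$.
For each nonisolated point of $\cC_y$, choose a slot of measure $n^{-2}$ among the normals that cut it.
By \eqref{eq:third-overlap}, all slots of $y$ can be made disjoint.
Choosing them greedily, and trimming by half-spaces $\{g_1\le s\}$, makes the choice measurable in $y$.

Let $H_y$ be the event that $\Pi_3$ meets every slot of $y$.
It implies that no point of $\cC_y$ survives.
Each slot is met with probability at least $1/(2n^2)$.
By (G1) and (G3),
\begin{equation}\label{eq:hole-prob}
  \Prb[H_y]\ge(1-\eps e^\eps)^{(1+\eps)V/\eps}\,(2n^2)^{-n^{1-\eps/4}}\ge e^{-(1+4\eps)V}.
\end{equation}

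\medskip\noindent\emph{Second moment.}
Put $\varrho(y,y')\coloneqq\Prb[H_y\mid H_{y'}]/\Prb[H_y]$.
Call a slot of $y$ \emph{touched} if its point $x$ is within $\mathfrak d$-distance $\delta$ of $\cC_{y'}$.
Given $H_{y'}$, the process $\Pi_3$ is stochastically dominated by an unconditioned copy with one independent extra point in each slot of $y'$.
There are at most $n^2$ extra points.
By \eqref{eq:third-overlap}, each falls in an untouched slot of $y$ with probability at most $n^4e^{-2n^\eps}$.
If it does, it multiplies the probability of meeting all untouched slots by at most $2n^2$.
Therefore
\[
  \varrho(y,y')\le(1+o(1))\prod_{\text{touched slots }E}\Prb[\Pi_3\cap E\ne\varnothing]^{-1}.
\]
Call $(y,y')$ \emph{near} if $\|y+y'\|\le\delta$ or $\|y-y'\|\le\delta$.
For other pairs no slot is touched, so $\varrho\le1+o(1)$.
For near pairs that are not entangled, $\varrho\le2^{k+1}(2n^2)^{n^{1-\eps/4}}\le e^k$.
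For entangled pairs, we use $\varrho\le1/\Prb[H_y]$.
By \eqref{eq:small-ball}, \eqref{eq:hole-prob}, and the choice of $V$,
\[
  \iint_{\text{near}}\varrho\le2(2\delta)^ne^k+n^{-(1-11\eps)n}e^{(1+4\eps)V}\le e^{-n}.
\]
Hence $W\coloneqq\int_{\mathcal Y}\1_{H_y}\Prb[H_y]^{-1}\dd y$ has mean at least $\eps/8$ and variance $o(1)$.

\medskip\noindent\emph{Concentration.}
Let $W_g$ be the part of this integral over the targets that have a slot containing $g$.
Let $\cO_{yy'}$ be the set of normals lying in a slot of $y$ and in a slot of $y'$.
Adding one normal fills at most one slot of each target.
By the Harris inequality, it increases $\Prb[H_y\cap H_{y'}]$ by a factor at most $4n^4$.
The Mecke formula and \eqref{eq:third-overlap} give
\[
  \E\sum_{g\in\Pi_3}W_g^2\le4n^4\iint\varrho(y,y')\,\mu_3(\cO_{yy'})\le4n^4\bigl(2n^4e^{-2n^\eps}+n^2e^{-n}\bigr)\le e^{-n^\eps}.
\]
So the event $\cB$ that $W\ge\eps/16$ and $\sum_gW_g^2\le4e^{-n^\eps}$ has probability at least $1/2$.
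Let $\cA$ be the event that no $H_y$, $y\in\mathcal Y$, occurs.
If $\xi\in\cB$ and $\zeta\in\cA$, then every target contributing to $W(\xi)$ has a slot containing a point of $\xi\setminus\zeta$.
Thus $\sum_{g\in\xi\setminus\zeta}W_g\ge\eps/16$.
Theorem~\ref{thm:talagrand}, with weights $\frac12e^{n^\eps/2}W_g$, gives $\Prb[\cA]\le2\exp(-c\eps^2e^{n^\eps})\le e^{-n^4}$.
\end{proof}

The probability in \eqref{eq:favorable} is far too small for a union bound over lattices.
However, almost every realization of $K_0$ is nearly contained in a favorable one.

\begin{proposition}\label{prop:fixed}
For every lattice with $\det\Lambda\ge\Delta$, we have $\Prb[\Lambda+K=\R^n]\le2e^{-n^4}$.
\end{proposition}

\begin{proof}
Regard $(\Pi_1,\Pi_2)$ as one Poisson process on a disjoint union, and give the points of the $i$th family weight $1/(2\sqrt{M_i})$.
By Theorem~\ref{thm:talagrand} and \eqref{eq:favorable}, except with probability $(5/\eps)e^{-n^6/4}$, a realization $\zeta$ admits a favorable $\xi$ with
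\[
  \#(\xi_i\setminus\zeta_i)\le2n^3\sqrt{M_i}\le n^4e^{t_i^2/4}\qquad\text{for }i=1,2.
\]
Fix such $\zeta$ and $\xi$, and let $L\coloneqq K_0(\xi\cap\zeta)$, which contains both $K_0(\zeta)$ and $K_0(\xi)$.

Let $\gamma'$ be the Gaussian measure with density proportional to $e^{-0.45n|x|^2}$.
Since all normals have length at most $1.01\sqrt n$, the complement of a slab of the $i$th family has $\gamma'$-measure at most $e^{-0.44t_i^2}$.
Adding the slabs of $\xi\setminus\zeta$ one at a time, Theorem~\ref{thm:sidak} gives $\gamma'(K_0(\xi))\ge(1-n^{-10})\gamma'(L)$.
On $B$ we have $1\le e^{0.45n(1-|x|^2)}\le|x|^{-0.9n}$.
Therefore
\[
  \vol(L\setminus K_0(\xi))\le2n^{-10}\int_{K_0(\xi)}|x|^{-0.9n}\dd x\le2n^{-9}v_0 .
\]
The targets that meet $L\setminus K_0(\xi)$ thus have measure $o(1)$.
Let $\mathcal Y$ consist of the remaining targets that are good for $\xi$.
For these, $y\cap K_0(\zeta)\subseteq y\cap K_0(\xi)$.
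Apply Proposition~\ref{prop:holes} to $\xi$ and $\mathcal Y$.
With probability at least $1-e^{-n^4}$ over $\Pi_3$, some target misses $K$.
\end{proof}

\section{Proofs of the main results}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We pass to all lattices by the net argument of Li and Liu~\cite{LL}.
Suppose that $\Lambda'+K=\R^n$ and $\det\Lambda'\ge(1+\eps)\Delta$.
Since $K\subseteq B$, the covering radius of $\Lambda'$ is at most $1$.
Its successive minima are then at most $2$, so it has a basis of vectors of length at most $n$.
Let $M'$ be the corresponding matrix.
As $\Delta\ge n^{-n}$, we have $\|M'^{-1}\|\le\|M'\|^{n-1}/\Delta\le n^{3n}$.

Round the entries of $M'$ to multiples of $n^{-4n}$, and call the result $M$.
Then $\|MM'^{-1}-I\|\le n^{-3}$, and hence
\[
  MM'^{-1}K\subseteq K+n^{-3}B\subseteq(1+n^{-2})K .
\]
Thus $\Lambda\coloneqq(1+n^{-2})^{-1}M\Z^n$ satisfies $\Lambda+K=\R^n$ and $\det\Lambda\ge\Delta$.
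There are only $\exp(O(n^3\log n))$ possible matrices $M$.
By Proposition~\ref{prop:fixed}, the probability that such a lattice $\Lambda'$ exists is at most $e^{-n^4/2}$.

On the other hand, $\vol(K)\le\vol(B)$ and \eqref{eq:volumes} give
\[
  \Prb[\vol(K)\ge(1-\eps)\eps v_0]\ge\eps^2v_0/\vol(B)\ge e^{-n}.
\]
Some realization therefore has at least this volume and no covering lattice of determinant at least $(1+\eps)\Delta$.
It is origin-symmetric and satisfies
\[
  \theta_L(K)\ge\frac{(1-\eps)\eps v_0}{(1+\eps)\Delta}=\frac{1-\eps}{1+\eps}(1-\sqrt\eps)\,n\log n .
\]
Choosing $\eps$ small in terms of $\eta$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorems~\ref{thm:upper} and~\ref{thm:lower}, for every $\eta>0$ and all large $n$,
\[
  (1-\eta)\,n\log n\le\Theta_L^{\mathrm{sym}}(n)\le\Theta_L^{\mathrm{conv}}(n)\le(1+\eta)\,n\log n .\qedhere
\]
\end{proof}

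\end{document}
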